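\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[equation]{Remark}
\newtheorem{example}[equation]{Example}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\Scal}{\mathrm{R}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\s}{\mathfrak{s}}

\title{\textsc{Monopoles and small eigenvalues of the conformal Laplacian}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The B\"ar-Dahl invariant, which counts small eigenvalues of the conformal Laplacian, is finite on closed, simply-connected manifolds of dimension three or at least five. This paper settles the remaining dimension: the invariant is infinite on every complex surface, and every symplectic 4-manifold, of general type. The reason is an inequality, uniform over all Riemannian metrics, which bounds every eigenvalue of the conformal Laplacian in terms of the lowest one. In particular, on a surface of general type, a lower bound on scalar curvature alone bounds all Laplace eigenvalues from above. The bound agrees with Weyl's law up to a universal factor.
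\end{abstract}

\section{Introduction}

Cheng's comparison theorem bounds the Laplace eigenvalues $0=\lambda_0<\lambda_1\leq\cdots$ of a closed manifold from above in terms of its diameter and a lower bound on Ricci curvature \cite{Ch75}. In dimension two, topology can take the place of the diameter. If a surface of genus at least two has scalar curvature $\Scal\geq -1$, then Korevaar's inequality \cite{K93} and the Gauss-Bonnet theorem give $\lambda_k\leq Ck$ for a universal constant $C$.

Half of this argument survives in dimension four. Let $M$ be the smooth manifold underlying a complex surface of general type, and let $K$ be the canonical class of its minimal model. LeBrun \cite{L96} showed that every Riemannian metric on $M$ with $\Scal\geq-1$ has volume at least $32\pi^2K^2$. The other half fails: in dimensions three and higher, every closed manifold has unit-volume metrics with $\lambda_1$ arbitrarily large \cite{CD94}. This paper shows that the eigenvalue bound holds nevertheless, and uses it to decide a finiteness problem for the conformal Laplacian.

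\subsection{Small eigenvalues}

Let $\mu_0<\mu_1\leq\cdots$ be the eigenvalues of the conformal Laplacian $L=-\frac{4(d-1)}{d-2}\Delta+\Scal$ of a closed, connected manifold $(M^d,g)$, $d\geq3$. B\"ar and Dahl \cite{BD03} defined $\kappa(M)$ as the least integer $k\geq0$ such that, for every $\varepsilon>0$, some metric on $M$ satisfies
\begin{equation}\label{eq:kappa}
\mu_k=1,\qquad\qquad |\mu_j|<\varepsilon\quad\text{for all }j<k.
\end{equation}
If there is no such integer, then $\kappa(M)=\infty$. The invariant vanishes exactly when $M$ admits a metric of positive scalar curvature, and it measures how badly this fails otherwise.

B\"ar and Dahl bounded $\kappa$ from below by a multiple of the $\hat A$-genus on spin manifolds. Using surgery, they proved that it is finite on every simply-connected manifold of dimension at least five. In dimension three it vanishes on simply-connected manifolds, by the Poincar\'e conjecture. Their methods leave finiteness in dimension four undecided, and to the author's knowledge it has remained so. A negative Yamabe invariant does not by itself answer the question, because (\ref{eq:kappa}) places no restriction on the volume.

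The answer in dimension four is negative (Corollary \ref{cor:kappa}): if $M$ is a complex surface or a symplectic 4-manifold of general type, then
\begin{equation}
\kappa(M)=\infty.
\end{equation}
For example, the quintic surface is simply-connected and has $\kappa=\infty$, although it is homeomorphic to a manifold with $\kappa=0$.

\subsection{Eigenvalue bounds}

The result follows from a quantitative estimate. Every Riemannian metric on a complex surface of general type has $\mu_0<0$ and satisfies, for all $k\geq1$ (Theorem \ref{thm:general type}),
\begin{equation}\label{eq:intro mu}
\mu_k\leq\Big(230\sqrt{k/K^2}+107\Big)\,|\mu_0|.
\end{equation}
The metric need not be compatible with the complex structure, and nothing is assumed about its volume, diameter or Ricci curvature. In particular (Corollary \ref{cor:Laplace}),
\begin{equation}\label{eq:intro lambda}
\Scal\geq-1\qquad\Longrightarrow\qquad\lambda_k\leq39\sqrt{k/K^2}+18.
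\end{equation}
A K\"ahler-Einstein metric with $\Scal=-1$ has $\lambda_k\sim\sqrt{k/K^2}$ as $k\to\infty$. Hence the leading term is optimal, up to the factor $39$, in both $k$ and $K^2$. An estimate like (\ref{eq:intro mu}) holds on any 4-manifold on which some convex combination of monopole classes has positive square (Corollary \ref{cor:hull}).

\subsection{Monopoles and harmonic spinors}

The proof has three steps. First, the Seiberg-Witten equations are solved with a weight built from the ground state of $L$. This produces a connection whose self-dual curvature is bounded \emph{pointwise} by $|\mu_0|$. Conformally rescaled monopole equations are due to LeBrun \cite{L01}. A weighted maximum principle for monopoles, and the use of a ground state as the weight, appear in work of Baldauf \cite{B22} on Perelman's operator $-4\Delta+\Scal$.

Second, the Dirac operator is coupled to the $n$-th power of this connection. The curvature term grows linearly in $n$, whereas the index grows quadratically. The equation is now linear, so the new spin-c structure need not have a nonzero Seiberg-Witten invariant.

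Third, many harmonic spinors force many small eigenvalues of $L$. Comparison principles of this kind go back to Gallot and Meyer \cite{GM88}, and one underlies the $\hat A$-genus bound of \cite{BD03}. The version needed here must apply to the test functions $|\psi|^{2/3}$, with constants independent of the number of spinors. It is proved by averaging over Gaussian harmonic spinors in a basis provided by Lewis's change of density \cite{Le78}.

\section{Preliminaries}

Throughout, $(M,g)$ is a closed, connected, oriented Riemannian 4-manifold with signature $\sigma(M)$. Integrals are taken with respect to the Riemannian measure. The conformal Laplacian is $L=-6\Delta+\Scal$, with quadratic form
\begin{equation}
Q(v)=\int_M\left(6|\nabla v|^2+\Scal v^2\right).
\end{equation}
Fix an $L^2$-orthonormal basis $f_0,f_1,\dots$ of real eigenfunctions, with $Lf_j=\mu_jf_j$ and $f_0>0$.

\subsection{Spin-c geometry}

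A spin-c structure $\s$ has Hermitian spinor bundles $W^\pm$ of rank two and a determinant line bundle, whose Chern class is denoted $c_1(\s)$. Every integral lift of $w_2(M)$ arises in this way. A unitary connection $A$ on the determinant line defines a Dirac operator $D_A:\Gamma(W^+)\to\Gamma(W^-)$. Its complex index and its Weitzenb\"ock formula are \cite{LM89}
\begin{equation}\label{eq:index}
\operatorname{ind}D_A=\frac{c_1^2(\s)-\sigma(M)}{8},
\qquad\qquad
D_A^*D_A=\nabla^*\nabla+\frac14\Scal+\frac12F_A^+\cdot\;.
\end{equation}
An imaginary 2-form $F$ acts on $W^+$ by the traceless Hermitian endomorphism $F^+\cdot$, which vanishes only where $F^+$ does. It is convenient to measure this action by the function
\begin{equation}
b(F)=2\,\|F^+\cdot\|_{\mathrm{op}}.
\end{equation}

\subsection{Harmonic spinors}

Harmonic spinors give subsolutions for the conformal Laplacian. This is the computation behind Hijazi's inequality \cite{H86}, in the form given by the refined Kato inequality \cite{CGH00}.

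\begin{lemma}\label{lem:Kato}
Let $\psi\in\ker D_A$ and $v=|\psi|^{2/3}$. Where $\psi\neq0$,
\begin{equation}\label{eq:subsolution}
Lv\leq-qv,\qquad\qquad q=\frac{2\langle F_A^+\cdot\psi,\psi\rangle}{|\psi|^2}.
\end{equation}
Moreover, if $b(F_A)\leq\Lambda$ for a constant $\Lambda$, then $v\in H^1(M)$ and $Q(v)\leq\Lambda\int_Mv^2$.
\end{lemma}

\begin{proof}
Put $s=|\psi|$. At a point where $s>0$, choose an orthonormal frame in which $\nabla s$ is a multiple of $e_1$. The Dirac equation gives $|\nabla_1\psi|^2\leq3\sum_{j\geq2}|\nabla_j\psi|^2$, and hence $|\nabla\psi|^2\geq\frac43|\nabla s|^2$. By (\ref{eq:index}),
\[
s\Delta s+|\nabla s|^2=\frac12\Delta s^2=|\nabla\psi|^2+\frac14(\Scal+q)s^2.
\]
Therefore
\[
\Delta v=\frac23s^{-4/3}\Big(s\Delta s-\frac13|\nabla s|^2\Big)\geq\frac16(\Scal+q)v,
\]
which is (\ref{eq:subsolution}).

For $\delta>0$, the function $v_\delta=\max(v-\delta,0)$ is Lipschitz and has compact support in $\{\psi\neq0\}$. Since $-q\leq b(F_A)\leq\Lambda$, testing (\ref{eq:subsolution}) against $v_\delta$ gives
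\[
6\int_M|\nabla v_\delta|^2\leq\int_M(\Lambda-\Scal)\,v\,v_\delta.
\]
Thus $v_\delta$ is bounded in $H^1$, and it converges uniformly to $v$ as $\delta\to0$. The second claim follows from weak lower semicontinuity.
\end{proof}

\section{Eigenvalues and harmonic spinors}

This section converts harmonic spinors into eigenvalues of $L$. Since $\psi\mapsto|\psi|^{2/3}$ is not linear, Lemma \ref{lem:Kato} cannot be inserted directly into the min-max principle. Instead, it is shown that $|\psi|^{2/3}$ fluctuates by a definite amount when $\psi$ is chosen at random, and that no single eigenfunction accounts for much of the fluctuation.

\begin{theorem}[Spectral comparison]\label{thm:comparison}
Suppose that $b(F_A)\leq\Lambda$ for a constant $\Lambda$, and that $\dim_{\C}\ker D_A\geq N\geq1$. Then $\mu_0\leq\Lambda$, and for every integer $0\leq k<N/3$,
\begin{equation}
\mu_k-\mu_0\leq\frac{18N}{N-3k}\,(\Lambda-\mu_0).
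\end{equation}
\end{theorem}

\begin{proof}
The inequality $\mu_0\leq\Lambda$ is immediate from Lemma \ref{lem:Kato}. By Lemma \ref{lem:Lewis}, there are $\psi_1,\dots,\psi_N\in\ker D_A$ such that, with $\rho=\sum_i|\psi_i|^2$ and $U=\{\rho>0\}$,
\begin{equation}\label{eq:Lewis}
\int_U\rho^{-1/3}\langle\psi_i,\psi_j\rangle=\delta_{ij},
\qquad\qquad
\int_M\rho^{2/3}=N.
\end{equation}
Give $\C^N$ the Gaussian probability measure $\pi^{-N}e^{-|z|^2}dz$, and define
\[
\psi_z=\sum_iz_i\psi_i,\qquad v_z=|\psi_z|^{2/3},\qquad a_j(z)=\int_Mv_zf_j,\qquad S=\E\int_Mv_z^2.
\]

\emph{Step 1: the total variance.} At $x\in U$, the vector $\psi_z(x)$ is a complex Gaussian in a space of dimension two, and its covariance has trace $\rho(x)$. Diagonalizing the covariance shows that $|\psi_z(x)|^2/\rho(x)$ is distributed as
\[
Y=tX_1+(1-t)X_2,
\]
where $t=t(x)\in[0,1]$ and $X_1,X_2$ are independent exponential variables of mean one. Lemma \ref{lem:moments} therefore gives
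\[
\E\,v_z(x)^2\geq\Gamma(\tfrac53)\rho(x)^{2/3},
\qquad\qquad
\Var v_z(x)\geq\tfrac1{18}\,\E\,v_z(x)^2.
\]
Outside $U$, every $v_z$ vanishes. Integrating over $M$, and applying Parseval's identity to $v_z-\E v_z$, yields
\begin{equation}\label{eq:total}
S\geq\Gamma(\tfrac53)N,
\qquad\qquad
\sum_{j\geq0}\Var a_j\geq\frac S{18}.
\end{equation}

\emph{Step 2: the variance of one coefficient.} Fix $j$. For $\delta>0$, set
\[
h(z)=\int_U\left(|\psi_z|^2+\delta\rho\right)^{1/3}f_j.
\]
This is an even $C^1$ function on $\C^N=\R^{2N}$. For $w\in\C^N$, (\ref{eq:Lewis}) gives $\int_U\rho^{-1/3}|\psi_w|^2=|w|^2$. By the Cauchy-Schwarz inequality,
\begin{align*}
|dh_z(w)|
&\leq\frac23\int_U\left(|\psi_z|^2+\delta\rho\right)^{-1/6}|\psi_w|\,|f_j|\\
&\leq\frac23|w|\left(\int_U\Big(\frac{|\psi_z|^2}{\rho}+\delta\Big)^{-1/3}f_j^2\right)^{1/2}.
\end{align*}
Thus $h$ is Lipschitz, and Lemma \ref{lem:moments} gives $\E|\nabla h|^2\leq\frac49\Gamma(\frac23)$.

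Write $h=\sum_ph_p$ for the decomposition into Hermite polynomials of degree $p$. The real coordinates have variance $\frac12$, so $\E|\nabla h|^2=\sum_p2p\,\E h_p^2$. Since $h$ is even, $h_1=0$, and hence
\[
\Var h\leq\tfrac14\,\E|\nabla h|^2\leq\tfrac19\Gamma(\tfrac23)=\tfrac16\Gamma(\tfrac53).
\]
As $\delta\to0$, the function $h$ converges uniformly to $a_j$. Combined with (\ref{eq:total}), this shows that
\begin{equation}\label{eq:single}
\Var a_j\leq\frac S{6N}.
\end{equation}

\emph{Step 3: conclusion.} By (\ref{eq:total}) and (\ref{eq:single}),
\[
\sum_{j\geq k}\E a_j^2\geq\sum_{j\geq k}\Var a_j\geq\frac S{18}-\frac{kS}{6N}=\frac{N-3k}{18N}\,S.
\]
On the other hand, Lemma \ref{lem:Kato} implies, for every $z$, that
\[
(\mu_k-\mu_0)\sum_{j\geq k}a_j(z)^2\leq Q(v_z)-\mu_0\int_Mv_z^2\leq(\Lambda-\mu_0)\int_Mv_z^2.
\]
Taking expectations and dividing by $S$ proves the theorem.
\end{proof}

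\section{Eigenvalues and monopoles}

This section constructs connections to which Theorem \ref{thm:comparison} applies with $\Lambda$ proportional to $|\mu_0|$. They come from the Seiberg-Witten equations \cite{W94}
\begin{equation}\label{eq:SW}
D_A\varphi=0,\qquad\qquad F_A^+\cdot=(\varphi\otimes\varphi^*)^\circ,
\end{equation}
where $\varphi\in\Gamma(W^+)$ and $\circ$ denotes the traceless part. If (\ref{eq:SW}) has a smooth solution for every metric on $M$, then the image of $c_1(\s)$ in $H^2(M;\R)$ is called a \emph{monopole class}. Solutions with $\varphi\equiv0$ are allowed.

\subsection{A pointwise curvature estimate}

The usual maximum principle for (\ref{eq:SW}) bounds $b(F_A)$ in terms of $\min\Scal$, which can be far more negative than $\mu_0$. A suitable weight replaces $\min\Scal$ by $\mu_0$. Write $\mu_-=\max(-\mu_0,0)$.

\begin{proposition}[Pointwise estimate]\label{prop:pointwise}
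Suppose that the equations (\ref{eq:SW}) for $\s$ have a solution for every metric conformal to $g$. Then the determinant line of $\s$ has a connection $A$ such that, with respect to $g$,
\begin{equation}
b(F_A)\leq\mu_-\quad\text{everywhere on }M.
\end{equation}
\end{proposition}

\begin{proof}
Let $u=f_0$, and let $(A,\tilde\varphi)$ solve (\ref{eq:SW}) for the metric $\tilde g=\Omega^2g$, where $\Omega=u^3$. Identify the spinor bundles of $g$ and $\tilde g$ isometrically in the standard way. Then $\tilde D_A=\Omega^{-5/2}D_A\Omega^{3/2}$, and Clifford multiplication by a 2-form with respect to $\tilde g$ is $\Omega^{-2}$ times that with respect to $g$. Hence $\varphi=\Omega^{3/2}\tilde\varphi$ satisfies the weighted equations
\begin{equation}
D_A\varphi=0,\qquad\qquad F_A^+\cdot=u^{-3}(\varphi\otimes\varphi^*)^\circ
\end{equation}
with respect to $g$. If $\varphi\equiv0$, then $b(F_A)=0$ and there is nothing to prove.

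Otherwise, set $v=|\varphi|^{2/3}$ and $h=v/u$. The endomorphism $(\varphi\otimes\varphi^*)^\circ$ has eigenvalues $\pm\frac12|\varphi|^2$, and $\varphi$ lies in the positive eigenspace. So $b(F_A)=u^{-3}|\varphi|^2=h^3$, and the function $q$ of (\ref{eq:subsolution}) also equals $h^3$. At a maximum point of $h$, the spinor is nonzero, $\nabla h=0$ and $\Delta h\leq0$. At that point,
\[
-h^3v\geq Lv=h\,Lu-12\langle\nabla h,\nabla u\rangle-6u\Delta h\geq\mu_0v.
\]
Therefore $\max_Mh^3\leq-\mu_0$.
\end{proof}

The estimate is conveniently recorded in cohomology. Define
\begin{equation}
B_g=\Big\{\big[\tfrac{i}{2\pi}F\big]\in H^2(M;\R)\;:\;F\text{ is a closed imaginary 2-form with }b(F)\leq\mu_-\Big\}.
\end{equation}
For $a\in H^2(M;\R)$, let $a^+$ be the self-dual part of its harmonic representative.

\begin{lemma}\label{lem:B}
The set $B_g$ has the following properties.
\begin{enumerate}
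\item[(a)] It is convex, symmetric about the origin, and contains every monopole class.
\item[(b)] If $a\in B_g$ and $c^+=ta^+$ with $|t|\leq1$, then $c\in B_g$.
\item[(c)] If it contains a class of positive square, then $\mu_0<0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) follows from Proposition \ref{prop:pointwise} and the fact that $b$ is a pointwise seminorm. In (b), the class $c-ta$ has an anti-self-dual harmonic representative, and adding such a form does not change $b$. For (c), if $\mu_0\geq0$, then every class in $B_g$ has an anti-self-dual representative, and so has nonpositive square.
\end{proof}

\subsection{The eigenvalue inequality}

Combining the pointwise estimate with the index theorem gives the main inequality of the paper.

\begin{theorem}\label{thm:main}
Let $k,n\geq1$ be integers. Suppose that a spin-c structure $\s$ satisfies
\begin{equation}
c_1(\s)\in nB_g,\qquad\qquad c_1^2(\s)-\sigma(M)\geq72k.
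\end{equation}
Then $\mu_0\leq0$ and $\mu_k\leq(27n+26)\,|\mu_0|$.
\end{theorem}

\begin{proof}
Every closed imaginary 2-form representing $-2\pi i\,c_1(\s)$ is the curvature of a unitary connection on the determinant line. Hence there is a connection $A$ with $b(F_A)\leq n\mu_-$. By (\ref{eq:index}), $\dim\ker D_A\geq9k$.

Apply Theorem \ref{thm:comparison} with $N=9k$ and $\Lambda=n\mu_-$. Its first conclusion, $\mu_0\leq n\mu_-$, rules out $\mu_0>0$. Its second conclusion then reads $\mu_k-\mu_0\leq27(n+1)|\mu_0|$.
\end{proof}

The convex hull of the monopole classes was introduced by LeBrun \cite{L09} to organize $L^2$ curvature estimates. It also controls the entire spectrum of $L$.

\begin{corollary}\label{cor:hull}
Suppose that a convex combination $\alpha$ of monopole classes of $M$ has $\alpha^2>0$. Then there is a constant $C$, independent of $g$ and $k$, such that every metric on $M$ has $\mu_0<0$ and
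\begin{equation}
\mu_k\leq\Big(230\sqrt{k/\alpha^2}+C\Big)|\mu_0|\qquad\text{for all }k\geq1.
\end{equation}
\end{corollary}

\begin{proof}
Lemma \ref{lem:B} gives $\alpha\in B_g$ and $\mu_0<0$. Write $\alpha=\sum_it_i\,c_1(\s_i)$ as a finite convex combination of monopole classes, and put $\beta=\sqrt{\alpha^2}$.

For odd $n\geq1$, choose integers $n_i\geq0$ with $\sum_in_i=n$ and $|n_i-nt_i|\leq1$. The class $c=\sum_in_i\,c_1(\s_i)$ lies in $nB_g$ by convexity. Since $n$ is odd, it reduces to $w_2(M)$, so it is the Chern class of a spin-c structure.

The differences $c-n\alpha$ stay in a bounded subset of $H^2(M;\R)$. Hence there is a constant $C_1>0$, independent of $g$ and $n$, such that $c^2-\sigma(M)\geq(n\beta-C_1)^2$ whenever $n\beta\geq C_1$. Apply Theorem \ref{thm:main} with the least odd $n\geq(\sqrt{72k}+C_1)/\beta$, and note that $27\sqrt{72}<230$.
\end{proof}

\section{Manifolds of general type}

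This section proves the results stated in the introduction. A smooth 4-manifold is said here to be of \emph{general type} if it has the form
\begin{equation}\label{eq:general type}
M=X\,\#\,\ell\,\overline{\CP}{}^2,\qquad\ell\geq0,
\end{equation}
where $(X,\omega_X)$ is a closed symplectic 4-manifold whose canonical class $K$ satisfies $K^2>0$ and $K\cdot[\omega_X]>0$. Taking $X$ to be a minimal model, this includes all symplectic 4-manifolds of Kodaira dimension two and all complex surfaces of general type.

The existence of monopoles is supplied by Taubes's theorem \cite{T94,T95}, in the following form. Let $(M,\omega)$ be a closed symplectic 4-manifold with canonical class $K_\omega$, and consider its canonical spin-c structure, which has $c_1=-K_\omega$.
\begin{itemize}
\item If $b^+(M)>1$, then (\ref{eq:SW}) has a solution for every metric.
\item If $b^+(M)=1$, let $\omega_g$ be a self-dual $g$-harmonic form with $[\omega_g]\cdot[\omega]>0$. Then (\ref{eq:SW}) has a solution for $g$ whenever $K_\omega\cdot[\omega_g]>0$.
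\end{itemize}
The last condition says that the unperturbed equations lie in Taubes's chamber. It depends only on the conformal class of $g$.

\begin{theorem}[Uniform eigenvalue bound]\label{thm:general type}
Let $M$ be of general type, with $X$ and $K$ as in (\ref{eq:general type}), and let $\sigma_+=\max(\sigma(X),0)$. Then every Riemannian metric on $M$ has $\mu_0<0$ and, for all $k\geq1$,
\begin{equation}\label{eq:symplectic bound}
\mu_k\leq\bigg(27\sqrt{\frac{72k+\sigma_+}{K^2}}+80\bigg)|\mu_0|.
\end{equation}
If $M$ is a complex surface of general type with minimal model $X$, then (\ref{eq:intro mu}) holds.
\end{theorem}

\begin{proof}
Regard $K$ as a class on $M$, and let $E_1,\dots,E_\ell$ be the exceptional classes. For any choice of signs, put $E=\sum_i\pm E_i$. Blowing up $X$ symplectically, and pulling back by the diffeomorphisms which reflect the $E_i$, gives a symplectic form $\omega$ on $M$ with
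\[
K_\omega=K+E,\qquad\qquad[\omega]=[\omega_X]-\delta E
\]
for some small $\delta>0$.

Fix a metric $g$. The first step is to show that the signs can be chosen so that
\begin{equation}\label{eq:claim}
K+E\in B_g\qquad\text{and}\qquad K\in B_g.
\end{equation}
If $b^+>1$, then $K+E$ and $K-E$ both lie in $B_g$, by Taubes's theorem and Lemma \ref{lem:B}(a). So does their average $K$.

If $b^+=1$, the signs are chosen depending on the metric, as in \cite{L96}. The classes of positive square form two opposite cones, and two such classes pair positively exactly when they lie in the same cone. Choose a self-dual harmonic form $\omega_g$ in the cone containing $K$, and choose the signs so that $E\cdot[\omega_g]\geq0$. Since $K\cdot[\omega]=K\cdot[\omega_X]>0$, the class $[\omega]$ lies in the same cone. Moreover,
\[
(K+E)\cdot[\omega_g]\geq K\cdot[\omega_g]>0.
\]
Taubes's theorem therefore applies to every metric conformal to $g$, and Proposition \ref{prop:pointwise} gives $K+E\in B_g$. Since $\omega_g$ spans the self-dual harmonic forms, the same inequality shows that $K^+=t(K+E)^+$ with $0<t\leq1$. Lemma \ref{lem:B}(b) now proves (\ref{eq:claim}).

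By Lemma \ref{lem:B}(c), $\mu_0<0$. For odd $n\geq1$, the class
\[
c=nK+E=(K+E)+(n-1)K
\]
reduces to $w_2(M)$, and it lies in $nB_g$ by (\ref{eq:claim}) and convexity. Since $E^2=-\ell$ and $\sigma(M)=\sigma(X)-\ell$,
\[
c^2-\sigma(M)=n^2K^2-\sigma(X).
\]
Thus Theorem \ref{thm:main} applies with the least odd $n\geq\sqrt{(72k+\sigma_+)/K^2}$. This $n$ exceeds the square root by at most two, which gives (\ref{eq:symplectic bound}).

Finally, a minimal complex surface of general type has $K^2-\sigma(X)=8\chi(\mathcal O_X)>0$; see \cite[Ch.\ VII]{BHPV}. The square root in (\ref{eq:symplectic bound}) is then at most $\sqrt{72k/K^2}+1$, and (\ref{eq:intro mu}) follows.
\end{proof}

\begin{corollary}[Laplace eigenvalues]\label{cor:Laplace}
Let $M$ be a complex surface of general type, and let $K$ be the canonical class of its minimal model. Every Riemannian metric on $M$ with $\Scal\geq-1$ satisfies
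\begin{equation}
\lambda_k\leq39\sqrt{k/K^2}+18\qquad\text{for all }k\geq1.
\end{equation}
In particular, $\lambda_1\leq57$, independently of the surface.
\end{corollary}

\begin{proof}
The min-max principle gives $\mu_j\geq6\lambda_j-1$ for all $j$. Thus $-1\leq\mu_0<0$, and (\ref{eq:intro mu}) implies $6\lambda_k\leq230\sqrt{k/K^2}+108$.
\end{proof}

\begin{remark}[Sharpness]
If $M=X$ and $K$ is ample, the Aubin-Yau theorem provides a K\"ahler-Einstein metric with $\Scal=-1$ and volume $32\pi^2K^2$. Weyl's law for this metric reads $\lambda_k\sim\sqrt{k/K^2}$. So the exponent of $k$ cannot be lowered, and the constant $39$ cannot be replaced by a number less than one. The hypothesis $K^2>0$ cannot be dropped either, since a Ricci-flat metric on the K3 surface has $\mu_0=0<\mu_1$.
\end{remark}

\subsection{The B\"ar-Dahl invariant}

The eigenvalue bounds are incompatible with (\ref{eq:kappa}) for every $k$.

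\begin{corollary}\label{cor:kappa}
If $M$ is of general type, or if some convex combination of its monopole classes has positive square, then $\kappa(M)=\infty$.
\end{corollary}

\begin{proof}
By Theorem \ref{thm:general type} and Corollary \ref{cor:hull}, every metric has $\mu_0<0$, which excludes $k=0$ in (\ref{eq:kappa}). For $k\geq1$, they give a constant $C_k$, independent of the metric, with $\mu_k\leq C_k|\mu_0|$. Hence no metric satisfies (\ref{eq:kappa}) with $\varepsilon<1/C_k$.
\end{proof}

\begin{example}[The quintic]
A smooth quintic $X\subset\CP^3$ is simply-connected and has $K^2=5$, so $\kappa(X)=\infty$. Together with \cite{BD03}, this shows that four is the only dimension $d\geq3$ in which a closed, simply-connected manifold can have infinite $\kappa$.

By Freedman's theorem \cite{F82}, $X$ is homeomorphic to $9\,\CP^2\#44\,\overline{\CP}{}^2$. The latter manifold has a metric of positive scalar curvature \cite{GL80}, so it has $\kappa=0$. Shrinking that metric makes $\lambda_1$ arbitrarily large while $\Scal$ stays positive. Thus both the finiteness of $\kappa$ and the bound (\ref{eq:intro lambda}) depend on the smooth structure.
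\end{example}

\begin{remark}
For a minimal elliptic surface $M$ of K\"ahler type with $b^+>1$, Proposition \ref{prop:pointwise} and Theorem \ref{thm:comparison} give $\kappa(M)\geq\chi(\mathcal O_M)/3$. Here $K^2=0$, so the index does not grow with $n$. Whether $\kappa$ is infinite in Kodaira dimension one is not decided by this paper.
\end{remark}

\appendix
\section{Appendix}

The first lemma is Lewis's change of density \cite{Le78} for the exponent $4/3$. The proof is included because the statement is needed for sections of a bundle.

\begin{lemma}\label{lem:Lewis}
Every $N$-dimensional complex space $V$ of smooth sections of a Hermitian vector bundle over $M$ has a basis satisfying (\ref{eq:Lewis}).
\end{lemma}

\begin{proof}
For $\Psi=(\psi_1,\dots,\psi_N)\in V^N$, let $I(\Psi)=\int_M\rho^{2/3}$, where $\rho=\sum_i|\psi_i|^2$. Let $\det\Psi$ be the determinant relative to a fixed basis of $V$. Since $I^{3/4}$ is a norm on $V^N$, the scale-invariant function
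\[
\log|\det\Psi|-\frac{3N}4\log I(\Psi)
\]
attains its maximum at some basis $\Psi$. Scale it so that $I(\Psi)=N$.

For a Hermitian matrix $H$, consider the bases $e^{tH}\Psi$. The corresponding functions $\rho_t$ all vanish on the same set and satisfy $|\partial_t\rho_t|\leq2\|H\|\rho_t$, so $I$ may be differentiated under the integral sign. Stationarity at $t=0$ gives
\[
\operatorname{tr}H=\sum_{i,j}H_{ij}\int_U\rho^{-1/3}\langle\psi_j,\psi_i\rangle.
\]
Since $H$ is arbitrary, the Hermitian matrix of integrals is the identity.
\end{proof}

\begin{lemma}\label{lem:moments}
Let $X_1,X_2$ be independent exponential random variables of mean one, and let $Y=tX_1+(1-t)X_2$ with $0\leq t\leq1$. Then
\begin{equation}
\E\,Y^{2/3}\geq\Gamma(\tfrac53),
\qquad
\E\,Y^{-1/3}\leq\Gamma(\tfrac23),
\qquad
\Var Y^{1/3}\geq\tfrac1{18}\,\E\,Y^{2/3}.
\end{equation}
\end{lemma}

\begin{proof}
Since $\E X_i^p=\Gamma(1+p)$, the first two inequalities follow from the concavity of $y^{2/3}$ and the convexity of $y^{-1/3}$.

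The sum $G=X_1+X_2$ has $\E G^p=\Gamma(2+p)$. It is independent of $X_1/G$, and hence of $Y/G$. By the Cauchy-Schwarz inequality,
\[
\big(\E Y^{1/3}\big)^2
=\Gamma(\tfrac73)^2\big(\E(Y/G)^{1/3}\big)^2
\leq\Gamma(\tfrac73)^2\,\E(Y/G)^{2/3}
=\frac{\Gamma(\frac73)^2}{\Gamma(\frac83)}\,\E Y^{2/3}.
\]
Since $\Gamma(\frac73)<1.191$ and $\Gamma(\frac83)>1.504$, the last quotient is less than $17/18$.
\end{proof}

\end{document}
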